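\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}

\begin{document}
\title{A topological local lemma for\\ simplicial complexes and matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a simplicial complex $X$ on $n$ vertices whose missing faces have dimension $d$, with at most $\Delta$ of them through each vertex. For $d=1$ the connectivity of $X$ is at least $n/(2\Delta)$, a bound that underlies many Hall-type theorems. For $d\geq 2$ the Lov\'asz local lemma suggests the order $n/\Delta^{1/d}$, but the connectivity of $X$ can be smaller than $dn/\Delta$. We show that the larger order is attained by an auxiliary complex: there is a simplicial map $Y\to X$ such that the part of $Y$ above any vertex set $S$ has connectivity at least $|S|/(4d\Delta^{1/d})$. The theorem allows vertex weights and missing faces of mixed dimensions. As an application we prove a local lemma for the bases of an arbitrary matroid. It yields packing, list coloring and rounding theorems whose bounds do not depend on the size of the ground set. We also obtain a Tverberg-type theorem for $X$.
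\end{abstract}

\section{Introduction}

Throughout, $X$ is a finite simplicial complex with vertex set $V$. The minimal subsets of $V$ that do not belong to $X$ are its \emph{missing faces}, and we write $\M_X$ for the family of these sets. Thus $X$ is the independence complex of the hypergraph $\M_X$. We call $X$ a \emph{$(d,\Delta)$-complex}, where $d,\Delta\geq 1$, if every missing face has dimension $d$ and every vertex lies in at most $\Delta$ missing faces. The subcomplex induced on $S\subset V$ is denoted by $X[S]$. We write $\eta(X)\geq k$ if $X$ is $(k-2)$-connected in the homotopical sense.

The topological Hall theorem \cite{AH,Me} states that if $V=V_1\cup\dots\cup V_m$ is a partition and $\eta(X[\bigcup_{i\in I}V_i])\geq |I|$ for all $I$, then some simplex of $X$ meets every class. Aharoni and Berger \cite{AB} extended it from partitions to matroids. To apply these theorems one needs lower bounds on $\eta$. For graphs the basic bound is the following.

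\begin{theorem}[Meshulam \cite{Me}; Aharoni, Chudnovsky, Kotlov \cite{ACK}]\label{thm:graph}
If $X$ is a $(1,\Delta)$-complex, then $\eta(X[S])\geq |S|/(2\Delta)$ for every $S\subset V$.
\end{theorem}

Aharoni, Berger and Meshulam \cite{ABM} refined the homological form of this bound by means of the Laplacian. Lew \cite{Lew} carried their method over to missing faces of higher dimension, and used it to strengthen the geometric Hall theorem of \cite{HMM}. Other bounds for such complexes, in terms of domination, appear in \cite{AB,ABGK}.

For $d\geq2$ there is a wide gap between these results and the probabilistic method. The Lov\'asz local lemma \cite{EL} finds a colorful simplex in a $(d,\Delta)$-complex once the classes have size $O(\Delta^{1/d})$. A topological proof would require connectivity of order $|S|/\Delta^{1/d}$, and no estimate of $\eta(X[S])$ can provide it. Indeed, take disjoint sets $U,W$ with $|U|=d$ and $|W|=\Delta$, and let the missing faces be the sets $U\cup\{w\}$, $w\in W$. The resulting complex is a union of two contractible complexes that meet in the boundary of $U$, so it is homotopy equivalent to $S^{d-1}$. A join of copies of it is a $(d,\Delta)$-complex with $\eta=d|V|/(d+\Delta)$. It has nonzero real cohomology in dimension $\eta-1$, so the Laplacian has no spectral gap there either.

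Our main result says that this obstruction disappears if $X$ is replaced by a suitable complex lying above it. For $x:V\to\R_{\geq0}$ and $S\subset V$ put
\[
x(S)=\sum_{v\in S}x_v,\qquad x^S=\prod_{v\in S}x_v .
\]
We say that $x$ is \emph{light} for $X$ if
\begin{equation}\label{eq:light}
\sum_{\mu\in\M_X,\ v\in\mu}4^{\dim\mu}\,(\dim\mu)!\;x^{\mu\setminus\{v\}}\leq 1
\qquad\text{for every } v\in V .
\end{equation}
Given a simplicial map $\pi:Y\to X$, let $Y_S$ be the subcomplex of $Y$ induced on the vertices that are mapped into $S$.

\begin{theorem}\label{thm:main}
If $x$ is light for $X$, then there are a finite complex $Y$ and a simplicial map $\pi:Y\to X$ such that
\[
\eta(Y_S)\geq x(S)\qquad\text{for every } S\subset V .
\]
\end{theorem}

For a $(d,\Delta)$-complex the constant function $1/q$ is light when
\begin{equation}\label{eq:q}
q=4\,(d!\,\Delta)^{1/d}\leq 4d\,\Delta^{1/d}.
\end{equation}
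This gives the analogue of Theorem \ref{thm:graph} in every dimension.

\begin{corollary}\label{cor:uniform}
For every $(d,\Delta)$-complex $X$ there is a simplicial map $Y\to X$ with $\eta(Y_S)\geq |S|/(4d\Delta^{1/d})$ for every $S\subset V$.
\end{corollary}

\begin{remarks}\leavevmode
\begin{enumerate}
\item The order $\Delta^{1/d}$ is optimal. In Section \ref{sec:bases} we give examples in which the value of $q$ in \eqref{eq:q} is best possible up to a factor $4d$.
\item We do not obtain the right dependence on $d$. For partitions the local lemma needs only classes of size $(e(d+1)\Delta)^{1/d}$ (see \cite{WW}), which is smaller than \eqref{eq:q} by a factor of order $d$. We do not know whether the factorial in \eqref{eq:light} can be replaced by an exponential. For the problem of the best constant in the case of partitions, see \cite{HW,SW}.
\end{enumerate}
\end{remarks}

The advantage of a connectivity bound over the local lemma is that it needs no independence. Our main application is a local lemma for matroids. Let $M$ be a matroid on $V$ with rank function $\rho$. A function $x:V\to\R_{\geq0}$ is \emph{fractionally spanning} if
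\[
x(V\setminus F)\geq\rho(V)-\rho(F)\qquad\text{for every flat } F .
\]
Every point of the base polytope has this property.

\begin{theorem}\label{thm:matroid}
If some function is both light for $X$ and fractionally spanning for $M$, then some base of $M$ is a simplex of $X$.

In particular, if $X$ is a $(d,\Delta)$-complex and $M$ has at least $4d\Delta^{1/d}$ pairwise disjoint bases, then $M$ has a base in $X$.
\end{theorem}

For a partition matroid, Theorem \ref{thm:matroid} is a local lemma for independent random variables, with the forbidden partial assignments as bad events. The probabilistic proof extends to spaces with a suitable negative dependence, such as the spanning trees of a complete graph \cite{LMS,HV}. We know of no earlier version for general matroids when $d\geq2$. Choosing a pair in each missing face and applying Theorem \ref{thm:graph} requires $2\Delta$ disjoint bases, and random rounding with a union bound requires a number that grows with $|V|$.

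Recall that the \emph{chromatic number} $\chi(N)$ of a loopless matroid $N$ is the least number of independent sets that cover its ground set. In the next theorem the contributions of the complex and of the matroids are added, not multiplied.

\begin{theorem}\label{thm:color}
Suppose that the constant function $1/q$ is light for $X$.
\begin{enumerate}
\item If a matroid on $V$ has at least $q+2r$ disjoint bases, then it has $r$ disjoint bases that are simplices of $X$.
\item Let $N_1,\dots,N_t$ be loopless matroids on $V$. If every vertex has a list of at least $q+2\sum_i\chi(N_i)$ colors, then $V$ can be colored from the lists so that each color class is a simplex of $X$ and is independent in every $N_i$.
\end{enumerate}
\end{theorem}

Since Theorem \ref{thm:matroid} allows missing faces of any size, it also gives a rounding theorem.

\begin{theorem}\label{thm:round}
Let $x$ be a point of the base polytope of a matroid on $V$. Let $S_1,\dots,S_m$ be subsets of $V$, with every element in at most $t$ of them, where $t\geq1$. Then there is a base $B$ such that
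\[
|B\cap S_j|\leq\bigl(16\,x(S_j)+1\bigr)\lceil\log_2(2t)\rceil\qquad\text{for all } j .
\]
\end{theorem}

When $x(S_j)\leq1$ for all $j$, this bound is $O(\log t)$. The earlier bounds for general matroids that we know are $O(t)$, by iterated relaxation \cite{KLS}, and $O(\log m/\log\log m)$, by randomized rounding \cite{CVZ}. For partition matroids the local lemma gives $O(\log t/\log\log t)$ \cite{LLRS}.

Theorem \ref{thm:main} has topological consequences as well. The following is a Tverberg-type theorem with forbidden sets. For forbidden pairs, results of this kind were proved by Engstr\"om \cite{En}.

\begin{theorem}\label{thm:tverberg}
Suppose that $1/q$ is light for $X$. Let $r$ be a prime, and assume that $|V|\geq(k+1)(q+2r)$. Then for every continuous map $f:|X|\to\R^k$ there are $r$ pairwise disjoint simplices of $X$ whose images have a common point.
\end{theorem}

The proof of Theorem \ref{thm:main} rests on a property of $Y$: a small set of vertices rules out only a small weight of possible apexes. For single simplices we can obtain such a property with no loss at all in the dimension, by a different argument.

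\begin{theorem}\label{thm:extension}
Let $x:V\to(0,1]$ satisfy $\sum_{\mu\in\M_X,\,v\in\mu}x^{\mu\setminus\{v\}}\leq 1/4$ for every $v\in V$. Then $X$ has a nonempty subcomplex $X'$ such that
\[
x\bigl(\{v\in V:\ \sigma\cup\{v\}\notin X'\}\bigr)\leq5|\sigma|\qquad\text{for every }\sigma\in X' .
\]
\end{theorem}

Thus one can maintain a simplex $\sigma$ of $X$ indefinitely against an adversary who deletes vertices at will, and who may demand a vertex from any set of weight greater than $5|\sigma|$. Invariants of this kind are used for embedding trees in \cite{FP,GH}.

Section \ref{sec:prel} contains two known topological tools. In Section \ref{sec:main} we construct $Y$ and prove Theorem \ref{thm:main}, in a form that also accommodates matroid constraints. Theorems \ref{thm:matroid} and \ref{thm:round} are derived in Section \ref{sec:bases}, and Theorems \ref{thm:color} and \ref{thm:tverberg} in Section \ref{sec:color}. Section \ref{sec:extension}, which is independent of the others, is devoted to Theorem \ref{thm:extension}.

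\section{Preliminaries}\label{sec:prel}

\subsection{Cones and connectivity}

All complexes are finite and contain the empty simplex. A complex is $(-1)$-connected if it has a vertex, and every complex is $n$-connected for $n\leq-2$. The \emph{star} of a vertex $y$ of $Z$ is the cone $\st(y)=\{\tau:\tau\cup\{y\}\in Z\}$.

\begin{theorem}[Nerve theorem {\cite[Theorem 10.6]{Bj}}]\label{thm:nerve}
Let a complex $Z$ be covered by finitely many subcomplexes. Suppose that for every $r\geq1$, every nonempty intersection of $r$ of them is $(n-r+1)$-connected. Then $Z$ is $n$-connected if and only if the nerve of the cover is $n$-connected.
\end{theorem}

Let $D$ be a set of vertices of $Z$. A vertex $y$ of $Z$ is an \emph{apex} for $D$ if $Z[D]\subset\st(y)$. We call $Z$ \emph{$m$-conic} if every set of at most $m$ vertices, including the empty set, has an apex. The next lemma is the total domination bound of \cite{Me,AB}. We include a proof, along the lines of \cite{Ka}.

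\begin{lemma}\label{lem:conic}
If $k\geq0$ and $Z$ is $2k$-conic, then $\eta(Z)\geq k+1$.
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=0$ the hypothesis says that $Z$ has a vertex. Let $k\geq1$, and cover $Z$ by the stars of its vertices. These are contractible.

Let $2\leq r\leq k+1$ and $Z'=\st(y_1)\cap\dots\cap\st(y_r)$. Let $D$ be a set of at most $2k-r$ vertices of $Z'$, and let $y$ be an apex in $Z$ for $D\cup\{y_1,\dots,y_r\}$. If $\tau\in Z'[D]$, then $\tau\cup\{y_i\}\in Z$ for every $i$, and therefore $\tau\cup\{y_i,y\}\in Z$ for every $i$. Hence $\tau\cup\{y\}\in Z'$. Taking $\tau=\emptyset$ shows that $y$ is a vertex of $Z'$. So $Z'$ is $(2k-r)$-conic. Since $2k-r\geq2(k-r+1)$, the induction hypothesis shows that $Z'$ is $(k-r)$-connected.

In particular, any $k+1$ stars have a common vertex. The nerve thus contains the $k$-skeleton of the simplex on its vertex set, and is $(k-1)$-connected. Theorem \ref{thm:nerve} with $n=k-1$ completes the proof.
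\end{proof}

\subsection{A Hall-type condition for matroids}

The following proposition is the theorem of Aharoni and Berger \cite{AB}, stated for a complex that is mapped to the ground set. Here too we give the short proof.

\begin{proposition}\label{prop:hall}
Let $M$ be a matroid on $V$ with rank function $\rho$, and let $\pi$ be a map from the vertices of a complex $Y$ to $V$. If
\[
\eta(Y_{V\setminus F})\geq\rho(V)-\rho(F)
\]
for every flat $F\neq V$, then $\pi(\tau)$ contains a base of $M$ for some $\tau\in Y$.
\end{proposition}

\begin{proof}
We may assume that $\rho(V)\geq1$. Let $K$ be the order complex of the poset of flats other than $V$. It is a cone with apex $\cl(\emptyset)$.

We construct a map $f:|K|\to|Y|$, one skeleton at a time, which sends each simplex $F_0\subsetneq\dots\subsetneq F_j$ into $|Y_{V\setminus F_0}|$. The boundary of such a simplex is already mapped into $|Y_{V\setminus F_0}|$, because the smallest flat of each of its faces contains $F_0$. Since $j+1\leq\rho(V)-\rho(F_0)$, the complex $Y_{V\setminus F_0}$ is $(j-1)$-connected, and the map extends over the simplex.

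Suppose that no set $\pi(\tau)$ is spanning. Then $\tau\mapsto\cl(\pi(\tau))$ is an order-preserving map from the nonempty simplices of $Y$ to the flats other than $V$. It induces a map $g:|Y|\to|K|$, which sends $|Y_{V\setminus F}|$ into the subcomplex spanned by the flats not contained in $F$. As $K$ is contractible, $g\circ f$ has a fixed point, by the Lefschetz theorem. This point lies in the relative interior of some simplex $F_0\subsetneq\dots\subsetneq F_j$. Its image lies in a subcomplex that does not have $F_0$ as a vertex, a contradiction.
\end{proof}

\section{The labelled complex}\label{sec:main}

In this section we prove the following statement. Theorem \ref{thm:main} is the case $t=0$.

\begin{theorem}\label{thm:general}
Let $x$ be light for $X$. Let $N_1,\dots,N_t$ be loopless matroids on $V$, with rank functions $\rho_i$, such that $x(A)\leq\lambda_i\rho_i(A)$ for all $A\subset V$ and all $i$. Put $\lambda=\sum_i\lambda_i$. Then there are a finite complex $Y$ and a simplicial map $\pi:Y\to X\cap N_1\cap\dots\cap N_t$ such that
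\[
\eta(Y_S)\geq\frac{x(S)}{1+2\lambda}\qquad\text{for every }S\subset V .
\]
Moreover, any group of permutations of $V$ that preserves $X$, $x$ and each $N_i$ acts on $Y$, and $\pi$ is equivariant.
\end{theorem}

A vertex of $Y$ will be a vertex of $X$ together with a family of sets that it forbids to later vertices. A later vertex that lies in a forbidden set must forbid the rest of that set. Passing links down to smaller sets in this way is familiar from the hypergraph container algorithm \cite{BMS,ST}. The point here is that every vertex carries its own family and its own bound on the weight of that family. The bound is therefore additive over any set of vertices of $Y$, whether or not it is a simplex, and this is what Lemma \ref{lem:conic} requires.

For a family $\F$ of subsets of $V$ and a vertex $v\in V$ define
\[
\F/v=\{F\setminus\{v\}:\ F\in\F,\ v\in F\},\qquad
w(\F)=\sum_{F\in\F}4^{|F|}\,|F|!\;x^F .
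\]
In this notation, \eqref{eq:light} reads
\begin{equation}\label{eq:own}
w(\M_X/v)\leq1\qquad\text{for every }v\in V .
\end{equation}
A \emph{labelled vertex} is a pair $y=(v,\F)$, where $v\in V$ and $\F$ is a family of subsets of $V$ such that
\[
\emptyset\notin\F,\qquad \M_X/v\subset\F,\qquad w(\F)\leq2 .
\]
We set $\pi(y)=v$. For two labelled vertices we write
\[
(u,\F)\to(v,\F')\qquad\text{if}\qquad \F/v\subset\F' .
\]
Let $Y$ be the family of all sets $\tau$ of labelled vertices with the following two properties.
\begin{enumerate}
\item[(a)] The elements of $\tau$ can be ordered as $y_1,\dots,y_s$ so that $y_a\to y_b$ whenever $a<b$.
\item[(b)] The set $\pi(\tau)$ is independent in each of $N_1,\dots,N_t$.
\end{enumerate}
Both properties pass to subsets, so $Y$ is a finite simplicial complex. The theorem follows from two facts about it.

\begin{proposition}\label{prop:simplicial}
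If $\tau\in Y$, then $\pi(\tau)\in X$.
\end{proposition}

\begin{proposition}\label{prop:apex}
Let $S\subset V$, and let $D$ be a set of labelled vertices with $x(S)>(\frac12+\lambda)|D|$. Then $D$ has an apex $y$ in $Y$ with $\pi(y)\in S$.
\end{proposition}

We first deduce the theorem, and prove the two propositions afterwards.

\begin{proof}[Proof of Theorem \ref{thm:general}]
By Proposition \ref{prop:simplicial} and property (b), $\pi$ is a simplicial map to $X\cap N_1\cap\dots\cap N_t$. Let $S\subset V$. We may assume that $x(S)>0$. Let $k\geq 0$ be the largest integer smaller than $x(S)/(1+2\lambda)$. If $|D|\leq2k$, then
\[
\left(\tfrac12+\lambda\right)|D|\leq(1+2\lambda)k<x(S).
\]
By Proposition \ref{prop:apex}, $Y_S$ is $2k$-conic. Lemma \ref{lem:conic} gives
\[
\eta(Y_S)\geq k+1\geq\frac{x(S)}{1+2\lambda}.
\]
Finally, a permutation $g$ that preserves $X$, $x$ and each $N_i$ acts on labelled vertices by $(v,\F)\mapsto(gv,g\F)$. This action preserves (a) and (b) and commutes with $\pi$.
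\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:simplicial}]
Suppose that $\pi(\tau)$ contains a missing face $\mu$, of dimension $d$. Choose one element of $\tau$ above each vertex of $\mu$, and list the chosen elements in the order given by (a):
\[
(v_0,\F_0),\ (v_1,\F_1),\ \dots,\ (v_d,\F_d).
\]
We show by induction on $i$ that $\{v_{i+1},\dots,v_d\}\in\F_i$. For $i=0$ this set belongs to $\M_X/v_0\subset\F_0$. For $i\geq1$, the induction hypothesis gives $\{v_i,\dots,v_d\}\in\F_{i-1}$, and hence
\[
\{v_{i+1},\dots,v_d\}\in\F_{i-1}/v_i\subset\F_i .
\]
The case $i=d$ says that $\emptyset\in\F_d$, which the definition of a labelled vertex excludes.
\end{proof}

For Proposition \ref{prop:apex} we need to know that most vertices inherit little weight from a given family. Let $\G$ be a family of nonempty subsets of $V$. Call $v\in V$ \emph{heavy} for $\G$ if $\{v\}\in\G$ or $w(\G/v)>1$.

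\begin{claim}\label{claim:heavy}
The set $H$ of vertices that are heavy for $\G$ satisfies $x(H)\leq w(\G)/4$.
\end{claim}

\begin{proof}
Let $\G_1$ consist of the singletons in $\G$, and put $\G_2=\G\setminus\G_1$. Let $H_1=\{v:\{v\}\in\G_1\}$. Then $x(H_1)=w(\G_1)/4$. Every $v\in H\setminus H_1$ has $w(\G_2/v)>1$. Therefore
\begin{align*}
x(H\setminus H_1)&\leq\sum_{v\in V}x_v\,w(\G_2/v)
=\sum_{F\in\G_2}\sum_{v\in F}4^{|F|-1}(|F|-1)!\;x^F\\
&=\sum_{F\in\G_2}4^{|F|-1}|F|!\;x^F=\frac{w(\G_2)}{4}.
\end{align*}
Adding the two estimates proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apex}]
Let $\G$ be the union of the families $\F$ over all $(u,\F)\in D$. Then $w(\G)\leq2|D|$. By Claim \ref{claim:heavy}, the vertices that are heavy for $\G$ have total weight at most $|D|/2$. The closure of $\pi(D)$ in $N_i$ has rank at most $|D|$, so its weight is at most $\lambda_i|D|$. Since $x(S)>(\frac12+\lambda)|D|$, some $v\in S$ is not heavy for $\G$ and lies in none of these closures.

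Put
\[
\F'=(\M_X/v)\cup(\G/v).
\]
Missing faces have at least two vertices and $\{v\}\notin\G$, so $\emptyset\notin\F'$. By \eqref{eq:own} and the choice of $v$,
\[
w(\F')\leq w(\M_X/v)+w(\G/v)\leq2 .
\]
Thus $y=(v,\F')$ is a labelled vertex. For every $(u,\F)\in D$ we have $\F/v\subset\G/v\subset\F'$, that is, $(u,\F)\to y$.

Let $\tau\in Y[D]$ with $y\notin\tau$. Placing $y$ after the elements of $\tau$ shows that $\tau\cup\{y\}$ satisfies (a). It satisfies (b) because $v$ lies outside the closure of $\pi(\tau)$ in each $N_i$. Hence $y$ is an apex for $D$.
\end{proof}

\section{Bases that avoid the missing faces}\label{sec:bases}

\begin{proof}[Proof of Theorem \ref{thm:matroid}]
Let $x$ be light and fractionally spanning, and take $\pi:Y\to X$ from Theorem \ref{thm:main}. For every flat $F$ of $M$,
\[
\eta(Y_{V\setminus F})\geq x(V\setminus F)\geq\rho(V)-\rho(F).
\]
By Proposition \ref{prop:hall}, some simplex $\pi(\tau)$ of $X$ contains a base.

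For the second statement, note that every base has at least $\rho(V)-\rho(F)$ elements outside $F$. So if $M$ has at least $q$ disjoint bases, then the constant function $1/q$ is fractionally spanning. Now use \eqref{eq:q}.
\end{proof}

The same argument shows that the order of magnitude in Corollary \ref{cor:uniform} cannot be improved. Fix $s>d$. Let $V$ consist of $m$ blocks of size $s$, and let $X$ be the complex of the sets with at most $d$ vertices in each block. It is a $(d,\Delta)$-complex with $\Delta=\binom{s-1}{d}$. Suppose that $q\geq1$ and that some $Y\to X$ satisfies $\eta(Y_S)\geq|S|/q$ for all $S$. Proposition \ref{prop:hall}, applied to the uniform matroid of rank $\lfloor ms/q\rfloor$, gives a simplex of $X$ of that size. Hence $\lfloor ms/q\rfloor\leq md$. If this holds for all $m$, then
\[
q\geq\frac sd>\frac{(d!\,\Delta)^{1/d}}{d},
\]
which is within a factor $4d$ of \eqref{eq:q}.

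\begin{proof}[Proof of Theorem \ref{thm:round}]
We split each $S_j$ into pieces. Every element with $x_v>1/16$ forms a piece by itself. The remaining elements are grouped greedily, and a piece is closed as soon as its weight exceeds $1/16$. Then every piece with at least two elements has weight at most $1/8$. All pieces of $S_j$ but at most one have weight greater than $1/16$, so there are at most $16\,x(S_j)+1$ of them.

Let $h=\lceil\log_2(2t)\rceil$, and let $X$ be the complex of the sets that meet every piece in at most $h$ elements. Its missing faces are the $(h+1)$-element subsets of the pieces. Each $v\in V$ lies in at most $t$ pieces. If $P$ is such a piece and $|P|\geq2$, then
\[
\sum_{A\subset P\setminus\{v\},\ |A|=h}x^A\leq\frac{x(P)^h}{h!}\leq\frac{1}{8^h\,h!}.
\]
The left side of \eqref{eq:light} is therefore at most $t\,2^{-h}\leq1$, and $x$ is light for $X$. It is also fractionally spanning. By Theorem \ref{thm:matroid}, $X$ contains a base $B$. This base has at most $h$ elements in each piece of $S_j$.
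\end{proof}

\section{Colorings and Tverberg partitions}\label{sec:color}

In this section we assume that $1/q$ is light for $X$. We use one construction three times. Given a finite list $L_v$ of colors for each $v\in V$, let
\[
W=\{(v,c):\ v\in V,\ c\in L_v\}.
\]
For $A\subset W$ and a color $c$, put $A_c=\{v:(v,c)\in A\}$. Let $\widehat X$ be the complex of all $A\subset W$ such that $A_c\in X$ for every $c$. Its missing faces are the sets $\mu\times\{c\}\subset W$ with $\mu\in\M_X$, so $1/q$ is light for $\widehat X$. In the same way, a matroid $N$ on $V$ defines a matroid $\widehat N$ on $W$, which is a direct sum of restrictions of $N$. Finally, let $P$ be the partition matroid on $W$ whose independent sets contain at most one element of each block $\{v\}\times L_v$.

\begin{proof}[Proof of Theorem \ref{thm:color}]
For the first part, let $M$ be the given matroid and take $L_v=\{1,\dots,r\}$ for all $v$. Every $A\subset W$ has rank at least $|A|/r$ in $P$. So Theorem \ref{thm:general} applies to $\widehat X$ and $P$, with $x=1/q$ and $\lambda=r/q$. It gives a map $\pi:Y\to\widehat X\cap P$ with
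\begin{equation}\label{eq:deleted}
\eta(Y_S)\geq\frac{|S|}{q+2r}\qquad\text{for every }S\subset W .
\end{equation}
The matroid $\widehat M$ has at least $q+2r$ disjoint bases. Hence a flat of corank $j$ in $\widehat M$ misses at least $(q+2r)j$ elements of $W$. By \eqref{eq:deleted} and Proposition \ref{prop:hall}, $\widehat X\cap P$ contains a base $A$ of $\widehat M$. The sets $A_1,\dots,A_r$ are bases of $M$ and simplices of $X$, and they are disjoint because $A\in P$.

For the second part, put $\ell=q+2\sum_i\chi(N_i)$. Every $A\subset W$ has rank at least $|A|/\chi(N_i)$ in $\widehat N_i$. Apply Theorem \ref{thm:general} to $\widehat X$ and $\widehat N_1,\dots,\widehat N_t$, with $x=1/q$ and $\lambda_i=\chi(N_i)/q$. We obtain a map
\[
\pi:Y\to\widehat X\cap\widehat N_1\cap\dots\cap\widehat N_t
\]
with $\eta(Y_S)\geq|S|/\ell$ for all $S\subset W$. The complement of a flat of corank $j$ in $P$ is a union of $j$ blocks, so it has at least $\ell j$ elements. By Proposition \ref{prop:hall}, some simplex in the image of $\pi$ contains a base of $P$. That base is the required coloring.
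\end{proof}

For Theorem \ref{thm:tverberg} we use Dold's theorem (see \cite[Theorem 6.2.6]{Ma}): if $G$ is a nontrivial finite group, then there is no equivariant map from an $n$-connected $G$-space to a free $G$-complex of dimension at most $n$.

\begin{proof}[Proof of Theorem \ref{thm:tverberg}]
Take $L_v=\Z_r$ for all $v$. Then $\widehat X\cap P$ is the $r$-fold deleted join of $X$, and $\Z_r$ acts on it by shifting the colors. Let $\pi:Y\to\widehat X\cap P$ be the map of \eqref{eq:deleted}. By the last assertion of Theorem \ref{thm:general}, it is $\Z_r$-equivariant. Moreover,
\[
\eta(Y)\geq\frac{r|V|}{q+2r}\geq(k+1)r\geq(k+1)(r-1)+1 .
\]
So $Y$ is $n$-connected for $n=(k+1)(r-1)-1$.

A point of the deleted join is a formal convex combination $\sum_{c\in\Z_r}t_cz_c$, where the points $z_c$ lie in pairwise disjoint simplices of $X$. Send it to
\[
\bigl(t_c,\ t_cf(z_c)\bigr)_{c\in\Z_r}\in(\R^{k+1})^{r}.
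\]
This map is continuous and equivariant. If its image meets the diagonal, then at some point all $t_c$ equal $1/r$ and all $f(z_c)$ coincide, as required. Otherwise, project to the orthogonal complement of the diagonal and normalize. Composing with $\pi$ gives an equivariant map from $|Y|$ to a sphere of dimension $n$. The action on this sphere is free because $r$ is prime. This contradicts Dold's theorem.
\end{proof}

\section{Missing faces of unbounded dimension}\label{sec:extension}

In this section we prove Theorem \ref{thm:extension}. The subcomplex $X'$ will be chosen to maximize a ratio of two partition functions of the hard-core model. That model is used for a related purpose in the container lemma of Campos and Samotij \cite{CS}.

For a nonempty family $A$ of subsets of $V$ put
\[
Z_A(x)=\sum_{\tau\in A}x^\tau,\qquad R(A)=\frac{Z_A(x)}{Z_A(x/4)} .
\]
We first show that the ratio grows when an absent vertex is put back.

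\begin{claim}\label{claim:addback}
Let $x$ be as in Theorem \ref{thm:extension}. Let $A$ be a subcomplex of $X$, and let $v\in V$ with $\{v\}\notin A$. Then
\[
A'=A\cup\bigl\{\tau\cup\{v\}:\ \tau\in A,\ \tau\cup\{v\}\in X\bigr\}
\]
is a subcomplex of $X$, and $R(A')\geq e^{x_v/3}R(A)$.
\end{claim}

\begin{proof}
The family $A'$ is closed under taking subsets, since $A$ and $X$ are. For any $F\subset V$, the map $\tau\mapsto\tau\setminus F$ is an injection from the members of $A$ that contain $F$ into $A$. Hence these members contribute at most $x^FZ_A(x)$ to $Z_A(x)$. If $\tau\in A$ and $\tau\cup\{v\}\notin X$, then $\tau$ contains $\mu\setminus\{v\}$ for some missing face $\mu$ through $v$. By the hypothesis on $x$, all such $\tau$ together contribute at most $Z_A(x)/4$. It follows that
\[
Z_{A'}(x)\geq\left(1+\tfrac34x_v\right)Z_A(x),\qquad
Z_{A'}(x/4)\leq\left(1+\tfrac14x_v\right)Z_A(x/4).
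\]
The function $\varphi(s)=\ln(1+3s/4)-\ln(1+s/4)$ is concave on $[0,1]$, with $\varphi(0)=0$ and $\varphi(1)=\ln(7/5)>1/3$. So $\varphi(x_v)\geq x_v/3$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extension}]
Choose a subcomplex $X'$ of $X$, containing the empty simplex, for which $R(X')$ is maximal. Let $\sigma\in X'$, and let
\[
L=\lk(X',\sigma)=\{\tau:\ \tau\cap\sigma=\emptyset,\ \tau\cup\sigma\in X'\}.
\]
We claim that
\begin{equation}\label{eq:link}
4^{|\sigma|}R(L)\geq R(X').
\end{equation}
For $\sigma=\emptyset$ this is an equality. Otherwise, split $X'$ into the simplices that contain $\sigma$ and those that do not. The second family is a subcomplex, so its ratio is at most $R(X')$. Since $R(X')$ is a weighted average of the two ratios, with positive weights, the first family has ratio at least $R(X')$. That ratio equals $4^{|\sigma|}R(L)$, which proves \eqref{eq:link}.

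Let $B=\{v\in V:\sigma\cup\{v\}\notin X'\}$. No element of $B$ is a vertex of $L$. Starting from $L$, apply Claim \ref{claim:addback} to the elements of $B$ one after another. The result is a subcomplex of $X$ with ratio at least $e^{x(B)/3}R(L)$. By the maximality of $X'$ and by \eqref{eq:link},
\[
e^{x(B)/3}R(L)\leq R(X')\leq4^{|\sigma|}R(L).
\]
Therefore $x(B)\leq(3\ln4)|\sigma|\leq5|\sigma|$.
\end{proof}

\end{document}
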